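\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}

\newcommand{\bR}{\mathbb R}
\newcommand{\bC}{\mathbb C}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fj}{\mathfrak j}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fs}{\mathfrak s}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Orbit closures in meromorphic strata}
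\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Zariski closure of the $\GL_2^+(\bR)$-orbit of a meromorphic differential is defined by real linear equations in period coordinates, provided that the flat surface has a handle, for example two cylinders that cross. Under this hypothesis the algebraic form of the theorems of Eskin--Mirzakhani--Mohammadi and Filip thus extends to strata with arbitrary zeros and poles. We also determine the structure of the tangent space to the closure.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In a stratum of holomorphic differentials, the closures of $\GL_2^+(\bR)$-orbits are defined by $\bR$-linear equations in the periods, by the work of Eskin, Mirzakhani and Mohammadi \cite{EM,EMM}. Filip \cite{Fil} proved that they are algebraic. In particular the Zariski closure of every orbit is a \emph{linear manifold}. By this we mean an irreducible algebraic subvariety whose local branches are defined by homogeneous $\bR$-linear equations in period coordinates.

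Linear manifolds in \emph{meromorphic} strata appear at the boundary of these orbit closures \cite{BDG}, and M\"oller and Mullane \cite{MM} began to classify the two-dimensional ones. What has been missing is the theorem that produces linear manifolds from orbits. The surfaces have infinite area, the ergodic theory is not available, and the ordinary closure is the wrong object. An orbit fills only one chamber of a meromorphic Teichm\"uller curve, and Bakker and Mullane \cite[Appendix]{MM} found a closed manifold that is defined by $\bR$-linear equations and is not algebraic.

This leaves the Zariski closure. By the Ax--Lindemann theorem of Bakker and Tsimerman \cite{BT}, it is defined by polynomial equations in the periods, so it is bi-algebraic in the sense of \cite{KL}. Bi-algebraic varieties need not be linear, see \cite{DM} and, for meromorphic strata of genus zero, \cite{Ben}. Nor is linearity a formal consequence of invariance. On a Hurwitz space of exact differentials the periods $u_i$ are algebraic functions, and the real planes in the quadric $u_1u_4=u_2u_3$ give an invariant set whose Zariski closure is not linear.

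In this paper we prove linearity under a hypothesis that can be read off the flat surface. Cylinders have finite area unless stated otherwise. We say that $(X,\omega)$ \emph{has a handle} if it contains
\begin{itemize}
\item[(a)] a cylinder whose core curve is crossed by a closed polygonal path that is everywhere positively transverse to the direction of the cylinder, or
\item[(b)] a non-separating closed saddle connection that is parallel to no other saddle connection.
\end{itemize}
The path in (a) may pass through zeros. Condition (a) holds if two cylinders cross. It therefore holds whenever there are infinitely many cylinders, as is the case on every holomorphic flat surface. If $\omega$ has a single zero, one cylinder suffices.

\begin{theorem}\label{thm:main}
Let $(X,\omega)$ be a meromorphic flat surface with a handle. Then the Zariski closure of its $\GL_2^+(\bR)$-orbit is a linear manifold.

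More generally, let $L$ be a connected immersed submanifold of a meromorphic stratum, locally defined by homogeneous $\bR$-linear equations in the periods. If some surface in $L$ has a handle, then the Zariski closure of $L$ is a linear manifold.
\end{theorem}

There is no condition on the number or the orders of the zeros and poles, or on the residues. We do not know whether the handle can be dispensed with. In particular the theorem says nothing in genus zero.

The proof also describes the closure. For a linear manifold with tangent space~$T$, let $T^0\subset T$ be the subspace of classes without residues, and let $p$ be its projection to $H^1(X)$. The following theorem extends to meromorphic strata the symplecticity \cite{AEM} and simplicity \cite{Wri14} of $p(T)$ and its Hodge-theoretic properties \cite{Moe,Fil}.

\begin{theorem}\label{thm:structure}
Let $M$ be a linear manifold in a meromorphic stratum. Suppose that $M$ contains a surface with a handle or, more generally, that the monodromy of $p(T^0)$ is unbounded. Then the following holds on every finite cover of the smooth locus of~$M$.
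\begin{itemize}
\item[i)] The local system $p(T^0)$ is irreducible and is a sub-variation of Hodge structures. In particular it is symplectic.
\item[ii)] A holomorphic one-form with class in $p(T^0)$ has its relative class in~$T^0$.
\item[iii)] The monodromy orbit of any $v\in T^0$ with $p(v)\ne0$ spans~$T^0$.
\end{itemize}
For the orbit closure in Theorem~\ref{thm:main} we have $T=\langle\Re\omega,\Im\omega\rangle+T^0$.
\end{theorem}

\begin{cor}\label{cor:dense}
Suppose that $(X,\omega)$ has no residues, and has either a handle of type~(b), or one of type~(a) whose cylinder is parallel to no other cylinder. Then the Zariski closure of its orbit is defined by linear equations with rational coefficients. If moreover the periods of a basis of the homology of~$X$ relative to the zeros are $\bQ$-linearly independent, then the orbit is Zariski dense in a component of the residue-zero locus.
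\end{cor}

To prove Theorem~\ref{thm:main} we choose a maximal real linear space $V$ inside the Zariski closure and show that it is invariant under the monodromy. In Section~\ref{sec:twists} the twist in the handle gives an invariant subspace $U\subset V$ that carries a Hodge structure. The difficulty is to show that, apart from the residues, no period of the closure is independent of~$U$. This is a question of flat geometry. We answer it by a criterion (Proposition~\ref{prop:criterion}) whose proof uses paths that leave the $\GL_2^+(\bR)$-orbit, modelled on the `pulling through' and `coordinate dancing' of \cite{MM}. No classification of invariant measures is used. The method also gives a short proof of the known holomorphic case (Remark~\ref{rem:holo}).

\section{Leaves and their monodromy}\label{sec:background}

This section fixes notation and recalls the flat geometry and the Hodge theory that we need.

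\subsection{Periods and leaves}
Let $Z$ and $P$ be the non-empty sets of zeros and poles, where zeros may have order~$0$. We label these points and add a level structure, so that strata are manifolds. Period coordinates take values in $E_\bC$, where
\[
E=H^1(X\setminus P,Z;\bR).
\]
Let $E^0=H^1(X,Z;\bR)\subset E$ be the subspace of classes without residues, and let $p\colon E^0\to H^1(X;\bR)$ be the projection. Classes in $\ker p$ are called \emph{exact}. They are given by functions on~$Z$. For $U\subset E^0$ we write $U_0=U\cap\ker p$. For a set $A$ of homology classes, $v|_A\in\bR^A$ denotes the tuple of values of $v\in E$.

A simple closed curve $\lambda\subset X\setminus(Z\cup P)$ defines a class $\lambda^*\in E^0$ by intersection. Up to a universal sign, the logarithm of its Dehn twist is
\[
\tau_\lambda\colon v\mapsto v(\lambda)\,\lambda^* .
\]

Let $y+U\subset E$ be a real affine subspace. A \emph{leaf} of $y+U$ is a connected component of the preimage of $y+U_\bC$ in the universal cover of the stratum. The orbit of $(X,\omega)$ is open in a leaf of $\langle\Re\omega,\Im\omega\rangle$, so the two have the same Zariski closure. Leaves are invariant under the shears $X\mapsto X^{(s)}$ that replace $\Re\omega$ by $\Re\omega+s\Im\omega$. A homology class is \emph{moving} if it does not vanish on~$U$. A saddle connection on the leaf that is not moving is horizontal and of constant length.

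\subsection{Boissy presentations and their faces}\label{sec:faces}
We refer to \cite[Section~3.3]{Boi} and \cite{Str,Tah} for the following facts. The \emph{core} of~$X$ is the convex hull of the saddle connections. It is compact and can be triangulated by saddle connections. A trajectory that leaves the core tends to a pole.

Cut $X$ along its vertical saddle connections. If no resulting component has finite area, then the vertical separatrices decompose $X$ into half-planes, infinite strips and half-infinite cylinders. If there are no vertical saddle connections at all, only half-planes and strips occur, and each side of a strip contains exactly one zero. The saddle connection that joins these two zeros from left to right is the \emph{edge} of the strip. The edges form a spine $G$ of $X\setminus P$ and a basis of $H_1(X\setminus P,Z;\bZ)$. The dual basis is given by vertical trajectories in the strips.

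Any choice of periods with positive real parts on the edges defines a surface with the same spine. If these periods are real, we call the surface \emph{real}. A leaf that contains one surface with spine $G$ thus contains all those with periods in $y+U_\bC$. Among them are the real surfaces of the polyhedron
\[
\Pi_G=(y+U)\cap\bR^G_{>0}.
\]
The set $A$ of edges that vanish at a boundary point $y_A$ of $\Pi_G$ is called a \emph{face} of the leaf. It is a \emph{facet} if $\dim U|_A=1$. Since $\Pi_G$ contains no line, a non-zero element of $U$ cannot vanish on all its facets.

Let $x\in U$ with $y_A+x\in\Pi_G$, and let $X_t$ be the real surface with periods $y_A+tx$. As $t\to0$ we obtain two real surfaces, possibly disconnected.
\begin{itemize}
\item The \emph{top level} $X^+$ is the limit away from~$A$. It has edges $G\setminus A$ and periods~$y_A$, and $E(X^+)=\{v\in E: v|_A=0\}$. Each boundary curve of a regular neighborhood of $A$ that is crossed by another edge shrinks to a zero of~$X^+$. We call these zeros the \emph{nodes}. The complement of $A$ in~$X$ is homeomorphic to the complement of the nodes in~$X^+$, together with some discs.
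\item The \emph{bottom level} $X^-$ is the limit of $t^{-1}X_t$ near~$A$. It has spine $A$, periods~$x$, and a pole for each node. Away from the poles, each compact subset embeds isometrically in $t^{-1}X_t$ for small~$t$.
\end{itemize}

\begin{lemma}\label{le:shear}
Let $X$ be a surface in a leaf, with a vertical saddle connection~$\beta$.
\begin{itemize}
\item[i)] If $X^{(s)}$ has no vertical saddle connection, then $\pm\beta$ is the sum of the edges of the strips that it crosses. These strips have width at most $|s||\beta|$. The lengths of the non-moving edges of $X^{(s)}$ are bounded below independently of~$s$.
\item[ii)] If the vertical direction of $X$ has no component of finite area, then the surfaces $X^{(s)}$ have no vertical saddle connection, and have a common spine, for all small $s$ of a given sign. The edges of this spine that are vertical on~$X$ form a face.
\end{itemize}
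\end{lemma}

\begin{proof}
For i), note that $\beta$ crosses all strips in the same sense, and that a non-moving edge is a horizontal saddle connection of~$X$ itself. In ii), a non-vertical saddle connection of $X$ has to cross a strip, and it does so inside the core. Its direction is therefore bounded away from the vertical, and the claims follow.
\end{proof}

\subsection{Hodge subspaces}\label{sec:hodge}
Let $N$ be an irreducible subvariety of the stratum, with smooth locus~$N^\circ$. The local system $E$ underlies an admissible variation of mixed Hodge structures on~$N^\circ$. Let $H$ be the identity component of the Zariski closure of its monodromy, and let $\fh\subset\End(E)$ be its real Lie algebra. Both are defined over~$\bQ$, and $\fh$ maps $E$ into $E^0$ and kills the exact classes. We pass tacitly to a finite cover of~$N^\circ$ with monodromy in~$H$.

The image of $\fh$ in $\End H^1(X)$ is semisimple \cite{Del71}. We write $\fh=\fl\ltimes\fn$, where $\fn$ acts trivially on $H^1(X)$ and $\fl$ is a Levi factor, which we identify with this image. We use two standard facts.
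\begin{itemize}
\item[(F1)] The simple factors of $\fl$ are absolutely simple, and at most one non-compact factor acts non-trivially on a given irreducible constituent of $H^1(X;\bC)$. See \cite[Section~1.3]{Del79}, which applies since the monodromy group is normal in the generic Mumford--Tate group \cite{And}.
\item[(F2)] Every Galois orbit of simple factors contains a non-compact one, because the monodromy is integral and Zariski dense.
\end{itemize}

We call an $H$-invariant subspace $U\subset E^0$ a \emph{Hodge subspace} if, at every point of~$N^\circ$, the space $p(U)$ is a non-zero Hodge substructure and every holomorphic one-form with class in $p(U)_\bC$ has its relative class in~$U_\bC$. Equivalently, the holomorphic forms with relative class in $U_\bC$ form a space of dimension at least $\frac12\dim p(U)>0$. This is a closed analytic condition. It therefore holds on the whole of any leaf in~$N$ that meets~$N^\circ$.

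\begin{lemma}\label{le:hodge}
Let $U\subset E^0$ be $H$-invariant. If $S=p(U)$ is irreducible and the action of $H(\bR)$ on $S$ is unbounded, then $U$ is a Hodge subspace.
\end{lemma}

\begin{proof}
By \cite[Proposition~1.13]{Del87} we have $H^1(X;\bC)=\bigoplus S_i\otimes M_i$, with pairwise non-isomorphic irreducible local systems $S_i$ that carry complex variations of Hodge structures, and constant Hodge structures~$M_i$. A constituent $S_i$ of $S_\bC$ is not unitary, so it has at least two Hodge types. Then $M_i$ has only one, and every flat subspace of $S_i\otimes M_i$ is a Hodge substructure. Hence so is~$S$.

The space $U/U_0$ is the image of a flat lift $\sigma\colon S\to p^{-1}(S)/U_0$ of the identity. By the theorem of the fixed part \cite{SZ},
\[
\Hom_H\bigl(S,p^{-1}(S)/U_0\bigr)\longrightarrow\End_H(S)
\]
is a morphism of mixed Hodge structures. It is injective, since $H$ acts trivially on $\ker p$. By strictness, $\sigma$ preserves the Hodge filtration.
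\end{proof}

\section{Twists in the Zariski closure}\label{sec:twists}

Throughout this section $L$ is a leaf of a real linear subspace $V_L\subset E$, and $N$ is the Zariski closure of its image. We identify $E$ with the fiber at a point of $L$ over~$N^\circ$. Let $\Per\colon\widetilde N\to E_\bC$ be the period map on the universal cover of~$N^\circ$, and let $Y$ be the Zariski closure of $H(\bC)\cdot (V_L)_\bC$.

\subsection{Polynomial equations}
The first step is the Ax--Lindemann theorem \cite[Theorem~5.4]{BT}. We recall its proof, since we need to identify the image.

\begin{prop}\label{prop:AL}
We have $\Per(\widetilde N)\subset Y$ and $\dim Y=\dim N$.
\end{prop}

\begin{proof}
The period torsor $\Omega\to N^\circ$ of \cite{BT} is an algebraic $H$-torsor of trivializations of the de Rham bundle. The flat trivializations form a Zariski dense leaf $\Sigma\subset\Omega$. Evaluation on~$\omega$ is an algebraic $H$-equivariant map $\ev\colon\Omega\to E_\bC$, and it restricts to the immersion $\Per$ on~$\Sigma$. The Ax--Schanuel theorem (\cite[Theorem~1.3]{BT}, \cite[Theorem~A]{BCFN}) states the following. If $\Omega'\subset\Omega$ is algebraic, and a component of $\Omega'\cap\Sigma$ has Zariski dense image in~$N^\circ$, then this component has codimension at least $\dim H$ in~$\Omega'$.

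Apply this to a component $\Omega'$ of $\ev^{-1}((V_L)_\bC)$ that contains the lift of a germ of~$L$. We get $\dim\Omega'\ge\dim V_L+\dim H$. So the fibers of $\ev$ have dimension at least $\dim H$ at all points of $H\cdot\Omega'$. This set is dense in~$\Omega$, since $\Omega'$ dominates~$N^\circ$. Hence $\ev(\Omega)$ has closure~$Y$, and $\dim Y\le\dim N$. The opposite inequality holds because $\Per$ is an immersion.
\end{proof}

\subsection{Twists are monodromies}
Part (a) of the next lemma is a version, for varieties not yet known to be linear, of Wright's cylinder deformation theorem \cite{Wri15}. Its proof by degeneration is in the spirit of \cite{BDG}.

\begin{lemma}\label{le:twist}
Let $X\in N^\circ$ lie on a leaf of a real linear subspace, and suppose that this leaf is contained in~$N$.
\begin{itemize}
\item[(a)] Let $C_1,\dots,C_k$ be all the cylinders of $X$ in some direction, with core curves $\lambda_i$ and moduli~$m_i$. Then $\sum m_i\tau_{\lambda_i}\in\fh$.
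\item[(b)] Let $\gamma$ be a handle of type (b), and let $\lambda_1,\lambda_2$ be the boundary curves of a regular neighborhood of~$\gamma$. Then $m_1\tau_{\lambda_1}+m_2\tau_{\lambda_2}\in\fh$ for some positive integers $m_1,m_2$.
\end{itemize}
\end{lemma}

\begin{proof}
Choose a smooth projective variety with a generically finite map onto the closure of $N/\bC^*$ in the multi-scale compactification \cite{BCGGM}, such that the complement of the preimage of $N^\circ/\bC^*$ is a normal crossing divisor. Consider a sequence in the leaf that lies in~$N^\circ$. Its terms can be joined to $X$ by paths in the leaf that stay in~$N^\circ$, and parallel transport along these paths preserves~$\fh$.

After lifting and passing to a subsequence, the sequence converges to a point at which the divisor is $z_1\cdots z_r=0$. Each node $e$ of the limit curve has a vanishing cycle $\lambda_e$ and a smoothing parameter $t_e=(\text{unit})\cdot\prod_j z_j^{a_{ej}}$. The monodromy about $z_j=0$ shows that
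\begin{equation}\label{eq:PL}
\sum_e a_{ej}\,\tau_{\lambda_e}\in\fh\qquad(j=1,\dots,r).
\end{equation}

In (b), rotate $\gamma$ to be vertical. A component of finite area would be bounded by one or both sides of~$\gamma$. This is impossible, as $\gamma$ does not separate and $X$ has a pole. So $\{\gamma\}$ is a face by Lemma~\ref{le:shear}. For a general choice of~$x$, a sequence of the surfaces $X_t$ lies in~$N^\circ$. It pinches exactly $\lambda_1$ and~$\lambda_2$. Now sum \eqref{eq:PL} over~$j$.

In (a), rotate the cylinders to be horizontal, and stretch the vertical direction by factors $K\to\infty$. We claim that $-\log|t_e|/2\pi K$ tends to $m_i$ if $\lambda_e=\lambda_i$, and tends to zero otherwise.

At a vertical node of the multi-scale limit, the flat metric on the plumbing annulus is comparable to a multiple of $|z|^{\kappa}|dz/z|$ with $\kappa\ge1$. The circles of this annulus have length bounded below, since stretching does not shorten curves. They all meet the edges of a fixed triangulation of the core, whose total length is~$O(K)$. Hence $|t_e|^{-\kappa}=O(K)$, and the limit is zero.

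The horizontal nodes correspond to the cylinders whose moduli tend to infinity, and these moduli are $-\log|t_e|/2\pi+O(1)$. The cylinder $C_i$ acquires modulus~$Km_i$. Any other cylinder of $X$ has holonomy $a+ib$ with $b\ne0$. It acquires modulus at most $K\cdot\operatorname{area}(\text{core})/(a^2+K^2b^2)$. This is $o(K)$ uniformly, because the holonomies form a closed discrete set. The claim follows.

The vector $(-\log|t_e|)_e$ stays at bounded distance from the span of the vectors $(a_{ej})_e$. The limit in the claim therefore lies in this span, and \eqref{eq:PL} gives~(a).
\end{proof}

\subsection{A maximal leaf}
We call a subspace $V\subset E$ \emph{generic} if $\dim (hV)|_A\le\dim V|_A$ for all $h\in H(\bR)$ and all finite sets $A$ of integral homology classes.

\begin{prop}\label{prop:maxleaf}
Suppose that some surface in $L$ has a handle. Then there is a generic subspace $V\subset E$ such that $H(\bC)\cdot V_\bC$ is dense in~$Y$, a leaf of $V$ lies in $N$ and meets~$N^\circ$, and $V$ contains a subspace $U$ as in Lemma~\ref{le:hodge}.
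\end{prop}

\begin{proof}
Having a handle is an open condition. (In case (b), the other separatrices parallel to $\gamma$ tend to poles, and this persists.) So there is a point of $L$ with a handle at which both $N$ and $Y$ are smooth. By Proposition~\ref{prop:AL}, a small neighborhood $\cO\subset\widetilde N$ of this point is mapped isomorphically onto an open subset of~$Y$.

Let $\cV$ be the set of real subspaces $V$ such that $H(\bC)\cdot V_\bC$ has closure $Y$ and $V_\bC$ meets $\Per(\cO)$. It contains~$V_L$. Each $V\in\cV$ has a leaf in $N$ through~$\cO$, and $hV\in\cV$ for $h\in H(\bR)$ near the identity. Choose $V\in\cV$ of maximal dimension. Replacing it by $hV$ for a very general such~$h$, we may assume that $V$ is generic.

Lemma~\ref{le:twist} gives an element $\xi=\sum m_i\tau_{\lambda_i}\in\fh$, with $m_i>0$, such that
\[
\dim V|_{\{\lambda_i\}}=1\qquad\text{and}\qquad p(\xi V)\ne0 .
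\]
For a handle of type (b) this is immediate. For type (a), apply the lemma at a very general point of the leaf of $V$ in~$\cO$. There, parallel core curves are proportional on~$V$. If the cylinders are horizontal, with heights~$h_i$, then $\xi(\Re\omega)=\sum h_i\lambda_i^*$, and this class does not vanish on the transverse path.

By genericity, $\xi$ has rank at most one on every~$hV$. Since $\xi^2=0$, the union of the spaces $\exp(s\xi)hV$ is Zariski dense in $hV+\xi hV$. For $h$ near the identity this sum therefore belongs to~$\cV$, and maximality gives $\xi hV\subset hV$. Hence \emph{$V$ is invariant under the ideal $\fj\subset\fh$ generated by~$\xi$.}

As the $m_i$ are positive, $\xi H^1(X)$ is spanned by the classes~$p(\lambda_i^*)$. So $p(V\cap E^0)$ contains a non-zero vector of $\fj\cdot H^1(X)$. By semisimplicity, there is a simple factor $\fs$ of $\fl$, in which $\xi$ has a non-zero component, that acts non-trivially on $p(V\cap E^0)$. We have $\fs\subset\fj$, because $(\fj+\fn)/\fj$ is nilpotent.

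We claim that no other factor $\fs'$ acts non-trivially on a constituent of $H^1(X;\bC)$ on which $\fs$ does. The intersection of $\fh$ with the span of the $\tau_{\lambda_i}$ is defined over~$\bQ$. So it contains a rational nilpotent element with non-zero component in~$\fs$, and all Galois conjugates of $\fs$ are non-compact. By (F2), some conjugate of $\fs'$ is non-compact. The corresponding conjugate of the constituent would contradict~(F1).

Now let $S\subset V\cap E^0$ be a non-trivial irreducible $\fs$-submodule. The sum of all non-trivial irreducible $\fs$-submodules of $E^0$ injects into $H^1(X)$. Hence $S$ is killed by the other factors of~$\fl$, and by the centralizer of $\fs$ in~$\fn$. The complement $[\fs,\fn]$ of this centralizer lies in~$\fj$ and maps $S$ to exact classes. Therefore $U=S+[\fs,\fn]S$ is an $\fh$-invariant subspace of~$V$. Its projection $p(U)\cong S$ is a non-trivial irreducible module for the non-compact factor~$\fs$.
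\end{proof}

\section{A criterion for exactness}\label{sec:criterion}

This section uses only flat geometry. Surfaces may be disconnected, with zeros and poles on each component. We fix a real surface $X$ with periods~$y$, a subspace $U\subset E$, and the leaf $\cL$ of $y+U$ through~$X$. We consider classes $w\in E$ with the following property.
\begin{itemize}
\item[(G)] If $A$ is a finite set of integral homology classes with $y|_A\in U|_A$, then $w|_A\in U|_A$.
\end{itemize}

\subsection{Moving saddle connections}

\begin{lemma}\label{le:moving}
Let $Q$ be a component of $X$ with $U|_Q\ne0$.
\begin{itemize}
\item[i)] Every zero of $Q$ is an endpoint of a vertical saddle connection on some surface in~$\cL$.
\item[ii)] The moving saddle connections on $Q$ that occur in $\cL$ span the relative homology of~$Q$.
\end{itemize}
\end{lemma}

\begin{proof}
Call a zero \emph{active} if it has the property in~i). By perturbing and shearing, the endpoints of any moving saddle connection are active. The vertical prongs at a zero can be labelled consistently along~$\cL$.

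We first show that \emph{every} prong at an active zero $z$ is the start of a saddle connection somewhere in~$\cL$. Suppose that $\beta$ starts along the prong~$\rho$, and let $\rho'$ be an adjacent prong. A small generic shear tilts $\beta$ into the sector between $\rho$ and~$\rho'$. The first strip that $\beta$ crosses has an edge $\gamma$ that leaves $z$ in this sector. By Lemma~\ref{le:shear}~i), $\gamma$ is moving. We may therefore change the imaginary parts of the periods, keeping the spine, so that $\gamma$ is inclined towards~$\rho'$. A further shear turns $\gamma$ onto~$\rho'$. Repeating this, we reach every prong.

Call a saddle connection $\gamma$ \emph{frozen} if it is not moving and if, as long as it persists in~$\cL$, it is never a side of a non-degenerate flat triangle with vertices at the zeros. The two closed vertical half-strips over $\gamma$ then contain no zero other than the endpoints, since the nearest such zero would span a triangle. So no zero can approach the interior of~$\gamma$, and $\gamma$ persists on all of~$\cL$. Moreover, the prongs adjacent to $\gamma$ never start a saddle connection. By the first step, both endpoints of $\gamma$ are inactive.

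Conversely, every saddle connection at an inactive zero is frozen, because a triangle has a non-horizontal side at each vertex. Hence the neighbors of an inactive zero in the spine are inactive. The spine of $Q$ is connected and has a moving edge. So all zeros of $Q$ are active, and no edge is frozen. An edge that is not moving is thus a side of a triangle somewhere in~$\cL$, and the other two sides are moving.
\end{proof}

The direction of a moving saddle connection may contain cylinders or minimal components, and then it does not define a facet. The next lemma gets around this.

\begin{lemma}\label{le:facets}
Suppose that $w$ satisfies (G) and vanishes on all facets of~$\cL$. Then $w$ vanishes on every component $Q$ with $U|_Q\neq0$.
\end{lemma}

\begin{proof}
If not, Lemma~\ref{le:moving} gives a surface $X'\in\cL$ with a moving saddle connection $\gamma$ such that $w(\gamma)\ne0$. We take $X'$ very general. Then $\gamma$ is not horizontal, there are no vertical saddle connections, and parallel saddle connections are proportional on $y+U$. By~(G), in each non-horizontal direction $w$ vanishes either on all saddle connections or on none.

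Write $w=\sum w_j\delta_j$ with $w_j\ne0$, where the $\delta_j$ are vertical trajectories in distinct strips of~$X'$. Now shear, with $s>0$ say, until $\gamma$ becomes vertical. Being homotopic to a vertical trajectory from pole to pole, in the complement of~$Z$, is an open condition on~$s$. Since $w(\gamma)\neq 0$, there is a first time $s_*$ at which it fails for one of these arcs, say for~$\delta_1$.

For $s<s_*$, the trajectories homotopic to $\delta_j$ cross the sides of a fixed triangulation of the core in a fixed order. Their parts in the core thus have bounded length. For the same reason, the edge of the strip of $\delta_1$ ranges over a finite set as $s<s_*$ runs through generic values. The class $w$ is non-zero on this edge. The width of the strip tends to zero as $s\to s_*$, since otherwise a limit of its middle lines would realize $\delta_1$ at time~$s_*$. So one of these edges, $\gamma_*$, is vertical on the surface $X_*$ reached at time~$s_*$. Hence $w$ is non-zero on all vertical saddle connections of~$X_*$, and each of them is crossed by some~$\delta_j$.

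Suppose that one of them bounds a component of finite area. This component lies in the core. View the trajectories $\delta_j$ for $s<s_*$ as lines on~$X_*$. They contain segments of bounded length that cross the component from boundary to boundary, with directions tending to the vertical. The horizontal displacements of these segments are non-zero and tend to zero. But segments of bounded length between vertical saddle connections have only finitely many horizontal displacements.

So there is no component of finite area. By Lemma~\ref{le:shear}~ii), $\gamma_*$ belongs to a face whose edges are parallel on~$X'$. This is a facet on which $w$ does not vanish, a contradiction.
\end{proof}

\subsection{Collapsing an exact facet}\label{sec:collapse}
We call a facet $A$ \emph{exact} if some exact class $u\in U$ is positive on~$A$. We represent $u$ by a function on~$Z$. Let $X^+$ and $X^-$ be the two levels, and put $U^+=\{v\in U:v|_A=0\}$. We scale $X^-$ to have periods $u|_A$. Its differential is then $df$, with $f=u$ at the zeros.

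The collapse can be undone by the local surgery that breaks up zeros \cite{EMZ}. Let $X'$ be a surface in the leaf of $y_A+U^+$ through~$X^+$, let $R$ be large, and let $t\in\bC^*$ be small. Remove the discs of radius $R|t|$ about the nodes of~$X'$. Remove from $X^-$ the components of $\{|f|>R\}$ at the corresponding poles, scale by~$t$, and glue. Finally, displace each zero $z$ of $X'$ that is not a node by~$t\,u(z)$.

The result has periods $\Per(X')+tu$. It depends continuously on $X'$ and $\log t$, and for $X'=X^+$ and $t>0$ we recover a surface in~$\Pi_G$. So the result lies in~$\cL$. If $X'$ is real and $t=\varepsilon e^{\pi ij}$ with $j\in\bZ$, then it is real, and its spine consists of $A$ and the edges of~$X'$.

\begin{lemma}\label{le:shrink}
Let $\gamma$ be an edge of a real surface $X'$ as above. Suppose that $\gamma$ ends at a node, or that it joins two other zeros with different values of~$u$. Then, for some~$j$, the length of $\gamma$ after the surgery is strictly decreasing in~$\varepsilon$.
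\end{lemma}

\begin{proof}
If $\gamma$ runs from $z_j$ to $z'_j$ after the surgery, then its length changes at the rate
\begin{equation}\label{eq:rate}
r_j=(-1)^j\bigl(u(z_j')-u(z_j)\bigr).
\end{equation}
This settles the second case. In the first case, as $j$ increases by one, an end of $\gamma$ at a node sweeps out an upper or lower half-plane of~$X^-$. Its endpoint passes from one extreme zero on the boundary of this half-plane to the other. Hence $-(r_j+r_{j+1})$ is the total length of the edges on the boundaries of the one or two half-planes swept out. As $j$ varies, all half-planes at the node occur, and one of them has an edge on its boundary.
\end{proof}

\subsection{The criterion}
Following the terminology of \cite{CW}, we call $U$ \emph{prime} if there is no partition of the components of $X$ into two non-empty sets $F,F'$ with $U=U|_F\oplus U|_{F'}$. In general $X$ is a disjoint union of \emph{prime factors} $F_i$, with $U=\bigoplus U_i$ and $U_i=U|_{F_i}$ prime. Removing exact classes by successive collapses is familiar from the holomorphic case, see e.g.\ \cite{AW}.

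\begin{prop}\label{prop:criterion}
Suppose that $U\subset E^0$ is prime, that $U\neq U_0$, and that the radical of the intersection form on $U$ is~$U_0$. Let $w\in E$ satisfy (G) and
\begin{itemize}
\item[(D)] $w|_A\in U_0|_A$ for every face $A$ of $\cL$ with $\dim U|_A=\dim U_0|_A+1$.
\end{itemize}
Then $w\in U_0$.
\end{prop}

\begin{proof}
We use induction on $\dim U_0$. If $U_0=0$, then $w$ vanishes on all facets, and $U$ is non-zero on every component. So Lemma~\ref{le:facets} applies. Now assume $U_0\neq0$, so that exact facets exist. We are free to change $w$ by elements of~$U_0$.

\smallskip
\emph{Passing to the top level.} Let $A$ be an exact facet, with $u$ and $U^+$ as in Section~\ref{sec:collapse}. By (G) we may arrange that $w|_A=0$. Classes in $U^+$ are supported away from~$A$, so their intersection numbers can be computed on~$X^+$. As $U=U^+\oplus\bR u$, the radical of $U^+$ is $U^+\cap U_0$. This is therefore also the space of classes in $U^+$ that are exact on~$X^+$.

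Let $F_i$ be the prime factors of~$X^+$, with $U^+=\bigoplus U_i$. Then $U^+\cap U_0=\bigoplus (U_i)_0$, and $(U_i)_0$ is the radical of~$U_i$. Call $F_i$ \emph{essential} if $U_i\ne(U_i)_0$. At least one factor is essential.

Property (G) passes to~$F_i$, by adding $A$ to the given set of classes. So does~(D). Indeed, the surgery lifts a face $B$ of the leaf of $F_i$ to a face $A\cup B$ of~$\cL$, and both dimensions in (D) go up by one. The induction hypothesis gives
\begin{equation}\label{eq:induction}
w|_{F_i}\in(U_i)_0\quad\text{for every essential factor }F_i .
\end{equation}
If all factors are essential for some~$A$, we are done.

Otherwise, choose the exact facet $A$ of $\cL$ and an inessential factor $F_2$ such that the number of edges of $F_2$ is as large as possible. Let $F_1$ be an essential factor. By \eqref{eq:induction} we may assume that $w$ vanishes on $A$ and on~$F_1$. We will construct a second exact facet inside~$F_1$. We note first that
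\begin{equation}\label{eq:nonode}
u|_{F_i}\notin U_i\quad\text{if $F_i$ has no node,}
\end{equation}
since otherwise $F_i$ would split off from $X$, and $U$ would not be prime.

\smallskip
\emph{A second facet.} We move $F_1$ in its leaf and keep the other factors fixed. If $F_1$ has a node, Lemma~\ref{le:moving}~i) gives a vertical saddle connection that ends there. If not, Lemma~\ref{le:moving}~ii) and \eqref{eq:nonode} give a vertical saddle connection on which $u$ is non-zero. In both cases, Lemma~\ref{le:shear}~i) yields real surfaces $X'$ with an arbitrarily short edge $\gamma\subset F_1$ to which Lemma~\ref{le:shrink} applies. The edges of $X'$ that vanish on $U_1$ keep lengths bounded below.

Perform the surgery with $j$ as in Lemma~\ref{le:shrink}, and call the resulting spine~$G'$. Increase $\varepsilon$ inside $\Pi_{G'}$ until a set $B$ of edges reaches length zero. The rates \eqref{eq:rate} lie in a fixed finite set. So, if $\gamma$ is short enough, $B$ consists of edges of $F_1$ that do not vanish on~$U_1$. After a generic perturbation of $X'$ in the directions of~$U_1$, the edges in $B$ are proportional on $U_1+\bR u$, and hence on~$U$. Thus $B$ is an exact facet.

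Let $X''$ be the top level of~$B$, and let $U''=\{v\in U: v|_B=0\}$. This space contains $U_i$ for $i\ne1$, and it contains $u+v_1$ for some $v_1\in U_1$.

\smallskip
\emph{The other factors merge.} We claim that $A$ and the edges of all $F_i$ with $i\ne1$ lie in a single prime factor of~$X''$. The edges in $A$ are proportional and non-zero on~$U''$, so they lie in one factor~$F$.

Let $Q$ be a component of $F_i$, with $i\neq 1$. Two edges that are consecutive at a zero of $Q$ are joined in $G'$ by a chain of consecutive edges of~$A$. If $Q$ has a node, one of these chains is non-empty. Collapsing $B$ does not affect the chains. So the edges of $Q$ lie in one component of~$X''$, and this component belongs to $F$ if $Q$ has a node.

Next, $U_i$ is the subspace of $U''$ supported on the edges of~$F_i$. A splitting of $U''$ therefore splits~$U_i$, and so $F_i$ lies in a single factor~$F'$ of~$X''$. Suppose that $F'\ne F$. Then $F_i$ has no node. The $F'$-part of $u+v_1$ vanishes on~$A$, so it lies in~$U^+$, and it agrees with $u$ on~$F_i$. This contradicts \eqref{eq:nonode} and proves the claim.

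The factor $F$ has more edges than~$F_2$, so it is essential. By \eqref{eq:induction} for the facet~$B$, the class $w$ agrees on $F$ with some $u'\in U_0$. In particular $u'|_A=0$, so $u'\in\bigoplus(U_i)_0$. Now $w$ agrees with $u'$ on $F_i$ for $i\ne1$, and vanishes on $A$ and~$F_1$. Hence $w\in U_0$.
\end{proof}

\section{Linearity}\label{sec:linearity}

We return to connected surfaces and to a subvariety $N$ with group~$H$. It remains to verify~(D). We do so by following the Hodge norm along a degeneration.

\begin{prop}\label{prop:key}
Let $V$ be a generic subspace with a leaf that lies in $N$ and meets~$N^\circ$, and let $W$ be the span of $H(\bR)\cdot V$. If $V$ contains a Hodge subspace~$U$, then $W\cap E^0=U$.
\end{prop}

\begin{proof}
The Hodge substructure $S=p(U)$ is symplectic. So it suffices to show that a class $w\in W\cap E^0$ with $p(w)$ orthogonal to $S$ lies in~$U_0$. Choose a real surface in the leaf of~$V$ whose periods $y\in V$ are very general. The leaf $\cL$ of $y+U$ through it is contained in the leaf of~$V$. We check the two conditions of Proposition~\ref{prop:criterion}.

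If $y|_A\in U|_A$, then $V|_A=U|_A$ by the choice of~$y$. Each $hV$ contains~$U$, so genericity gives $(hV)|_A=U|_A$. Hence $W|_A=U|_A$, which proves~(G).

Let $A$ be a face as in~(D), with surfaces $X_t$ and $X^\pm$ as in Section~\ref{sec:faces}. The map $U\to U|_A/U_0|_A\cong\bR$ descends to a functional $\alpha$ on~$S$. We claim that its Hodge norm on $X_t$ tends to zero.

Let $\eta_t$ be holomorphic forms of norm one on~$X_t$, with classes in~$S_\bC$. Their relative classes lie in~$U_\bC$. Any sequence of them with $t\to0$ has a subsequence that converges, locally uniformly, to a square integrable holomorphic form $\eta$ on the complement of the poles of~$X^-$. This form extends over the poles. Exact classes vanish on closed cycles, so the periods of $\eta_t$ on the cycles of the graph $A$ are real multiples of~$\alpha(\eta_t)$. Since $A$ is a spine of~$X^-$, all absolute periods of $\eta$ lie on a real line. Hence $\eta=0$. So the periods of $\eta_t$ on all edges of $A$ tend to zero, and $\alpha(\eta_t)\to0$ as claimed.

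Let $\alpha^\sharp\in S$ be the symplectic dual of~$\alpha$. Its Hodge norm tends to zero as well. A closed curve in $X^+$ that avoids the nodes and poles has bounded extremal length on~$X_t$, so $\alpha^\sharp$ vanishes on it. Thus $\alpha^\sharp$ restricts to zero on the complement of~$A$, and it is Poincar\'e dual to a real cycle $\lambda$ in the graph~$A$. We have $v(\lambda)=\alpha(v)$ for $v\in U$, and $w(\lambda)=0$ by orthogonality.

By (G), $w|_A=v|_A$ for some $v\in U$. Then $\alpha(v)=v(\lambda)=w(\lambda)=0$. This means that $w|_A\in U_0|_A$, which is~(D).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may replace the orbit, or~$L$, by the leaf in which it is open. Take $V$ and $U$ from Proposition~\ref{prop:maxleaf}. By Lemma~\ref{le:hodge} and Proposition~\ref{prop:key},
\[
\fh\cdot W\subset W\cap E^0=U\subset V .
\]
So $V$ is $H$-invariant, and $Y=V_\bC$. By Proposition~\ref{prop:AL}, $N$ is a linear manifold with tangent space~$V$.
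\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
If $M$ contains a surface with a handle, then the monodromy of $p(T^0)$ is unbounded by Proposition~\ref{prop:maxleaf}. Choose an $H$-irreducible subspace $S\subset p(T^0)$ with unbounded action. Let $U\subset T^0$ be any $H$-invariant subspace with $p(U)=S$, for example $T^0\cap p^{-1}(S)$. It is a Hodge subspace by Lemma~\ref{le:hodge}, and Proposition~\ref{prop:key} for $V=T$ gives $U=T^0$. This proves i), ii) and~iii). Finally, the tangent space of an orbit closure is spanned by $H(\bR)\cdot\langle\Re\omega,\Im\omega\rangle$, and $\fh\cdot T\subset T^0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:dense}]
Here $T=T^0$. The twist given by Lemma~\ref{le:twist} has rank one. Its image lies in $T$ and is spanned by a rational class $v$ with $p(v)\ne0$. By Theorem~\ref{thm:structure}~iii), $T$ is defined over~$\bQ$. If the periods are $\bQ$-linearly independent, this forces $T=E^0$.
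\end{proof}

\begin{rem}\label{rem:holo}
For holomorphic differentials Section~\ref{sec:twists} applies, with handles of type~(a), and Section~\ref{sec:criterion} is not needed. Let $V$ be the maximal subspace chosen there, and let $U$ be the sum of its Hodge subspaces. At a very general point $(X,\omega)$ of its leaf, the proof of Proposition~\ref{prop:maxleaf} shows that $p(\sum h_i\lambda_i^*)\in p(U)$ for every cylinder direction. The component $\eta$ of $\omega$ orthogonal to $p(U)$ is holomorphic, and it vanishes on all core curves, since parallel ones are positively proportional on~$V$.

Cylinder directions are dense \cite{Mas} and almost all directions are uniquely ergodic \cite{KMS}. So the span of the core curves contains the Poincar\'e duals of $\Re\omega$ and $\Im\omega$. Hence $\int\eta\wedge\bar\eta=\int\eta\wedge\bar\omega=0$. It follows that $p(V)=p(U)$, so $V=U+V_0$ is $H$-invariant. This recovers the linearity of Zariski closures of orbits without using \cite{EM,EMM,Fil}. It does not recover their statement about ordinary closures.
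\end{rem}

\end{document}
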